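\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage{hyperref}

\title[Maximal violation of additivity]{Maximal violation of additivity for the minimum output von Neumann entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gap}{gap}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\Y}{\mathcal{Y}}
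\newcommand{\by}{\mathbf{y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\begin{document}

\begin{abstract}
If one of two quantum channels has output dimension $d$, then their minimum output entropy can fail to be additive by at most $\log d$. Hayden and Winter showed that this bound is asymptotically attained for R\'enyi entropies of order $p>1$. We prove that it is also asymptotically attained for the von Neumann entropy, and simultaneously for all orders $0\le p\le1$: the largest possible violation is $\log d-O(\log\log d)$. The channels are explicit. The proof rests on an absorption property of tensor products of unitary matrices that holds in every state.

We derive two further results: (i) a channel with $n$ output qubits and a second channel, both with Holevo information at most $3/n$, can jointly have Holevo information $n-O(\log n)$, and (ii) any fraction $1-\eps$ of the maximal violation can be achieved with all input and output qubit counts linear in the violation.
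\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Size of Additivity Violations}

This paper determines, to leading order, how much output entropy can be saved by feeding an entangled state into two quantum channels. The answer is that essentially all the entropy of one channel can be absorbed by the other.

Throughout, a {\it channel} is a completely positive trace-preserving map between matrix algebras, and logarithms are in base $2$. The R\'enyi entropy of a density matrix $\rho$ is $S_p(\rho)=(1-p)^{-1}\log\Tr\rho^p$, with the limiting cases $S_0(\rho)=\log\rank\rho$ and $S_1(\rho)=S(\rho)=-\Tr\rho\log\rho$. For channels $\Phi$ and $\Psi$, we write
$$H_p(\Phi)=\min_\rho S_p\big(\Phi(\rho)\big)$$
and
$$\gap_p(\Phi,\Psi)=H_p(\Phi)+H_p(\Psi)-H_p(\Phi\otimes\Psi).$$
Product inputs show that the gap is nonnegative. It is also well known that $H_p(\Phi\otimes\Psi)\ge H_p(\Phi)$ (see Section \ref{Sec:Upper}). Hence, if $\Psi$ has output dimension $d$, then
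\begin{align}\label{Eq:Trivial}
0\le\gap_p(\Phi,\Psi)\le H_p(\Psi)\le\log d.
\end{align}
For $p>1$, random channels show that the upper bound cannot be improved.

\begin{proposition}[{\cite{HW}}]\label{Prop:HW}
For every fixed $p>1$, there are pairs of channels with output dimension $d\to\infty$ and $\gap_p=(1-o(1))\log d$.
\end{proposition}

The case $p=1$ is the one that governs communication. By a theorem of Shor \cite{Shor}, its additivity is equivalent to that of the entanglement of formation, and to that of the {\it Holevo information}
$$\chi(\Phi)=\sup_{(\lambda_k,\rho_k)}\Big[S\Big(\sum_k\lambda_k\Phi(\rho_k)\Big)-\sum_k\lambda_kS\big(\Phi(\rho_k)\big)\Big],$$
where the supremum runs over finite ensembles of input states. Hastings \cite{Hastings} proved that $\gap_1$ can be positive; see \cite{ASW,Collins} for other proofs. Belinschi, Collins and Nechita \cite{BCN} obtained violations of almost one bit. Unbounded violations in finite dimension were found only recently, by Wang.

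\begin{proposition}[{\cite[Theorem 1.1]{Wang}}]\label{Prop:Wang}
Let $K\ge2$ be an integer such that
$$r_K=\frac1K-\frac{2\ln(1+9/K)}{\ln K}>0.$$
There are channels $T_n$ with output dimension $K^n$ and $\Theta_K(n^2)$ input qubits such that
$$\chi(T_n\otimes T_n)-2\chi(T_n)\ge\big(r_K-o(1)\big)\log K^n.$$
\end{proposition}

The fraction of \eqref{Eq:Trivial} obtained in this way is very small: the choice $K=\lceil e^{19}\rceil$ discussed in \cite{Wang} gives $r_K\approx3\cdot10^{-10}$. Deterministic constructions with unbounded gaps are due to Shou and Gorshkov \cite{SG} and to Cheng, Lovitz and Wu \cite{CLW}, and further constructive examples appear in \cite{LW,Wu,ZZCW1}. For $p<1$, additivity was disproved near $p=0$ in \cite{CHLMW} and at every order in \cite{LLNW}. A violation of almost one bit at all orders simultaneously is given in \cite{ZZCW2}.

To our knowledge, it has remained open whether the bound \eqref{Eq:Trivial} is asymptotically attained at $p=1$. Two related questions have been raised. First, Brand\~ao, Eisert, Horodecki and Yang \cite{BEHY} asked to what extent entangled inputs can improve a noisy channel, and Winter and Yang \cite{WY} studied the same question with an arbitrary auxiliary channel. Both papers prove that a noisy channel never becomes exactly perfect. Second, Hayden and Penington \cite{HP} considered {\it extensive} violations, in which the gap is proportional to the numbers of both input and output qubits. The existence of such violations is left open in \cite{Wang}. We settle the sharpness of \eqref{Eq:Trivial} in {\bf Theorem \ref{Th:Main}}, and we answer these two questions in {\bf Corollaries \ref{Cor:Holevo} and \ref{Cor:Extensive}}.

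\subsection{Absorption in Arbitrary States}

Our strategy has parallels with the work of Collins, Gaudreau Lamarre and Male \cite{CGM} on absorption in tensor products. They prove that the asymptotic freeness of Haar unitary matrices $U_\ell$ passes to tensor products $U_\ell\otimes V_\ell$, even in states that are far from tracial. Their method is to use invariance under a group to expand an unknown state into finitely many elementary terms. Positivity then bounds each coefficient by a power of the dimension, whose exponent is read off a graph.

Both ideas have analogues here. Our channels are built from tensor products $\gamma_{y,i}\otimes P_{y,i}$. The first factors obey an uncertainty relation, which passes to the tensor products in every state; this controls the channel $\Psi$. The channel $\Phi$ is controlled by an expansion over the orbits of a group, with coefficients bounded through positivity in terms of the nullity of a graph. There is one essential difference. In \cite{CGM} the state is fixed before the random matrices are drawn, whereas the input of a channel may depend on the channel. We work with anticommuting unitaries, for which absorption is an exact identity. In particular, no theorem of \cite{CGM} is needed.

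Several ingredients have known origins. Testing a pair of channels on a Bell state goes back to \cite{HW}. Anticommutation was used for entropic uncertainty relations in \cite{WW}, and for monogamy relations in \cite{KPRLK}. The channel $\Psi$ is a quantum one-time pad \cite{AMTW} whose key is obtained by measuring part of the input; Clifford unitaries, measurement and feedforward also appear in \cite{CLW}. Selecting many measurements with one short seed, and analyzing the outcomes one at a time, is in the spirit of \cite{NW}. Finally, bounding the output purity of all tensor powers of a channel that announces its random choices is a method of Smith and Smolin \cite{SS}.

\subsection{Main Result and Corollaries}

\begin{definition}
We let $\Delta_p(d)$ denote the supremum of $\gap_p(\Phi,\Psi)$ over all channels $\Psi$ with output dimension at most $d$ and all channels $\Phi$.
\end{definition}

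\begin{theorem}\label{Th:Main}
For every $d\ge4$ and every $p\in[0,1]$,
$$\log d-8\log\log d-11\le\Delta_p(d)\le\log d.$$
A single pair of channels achieves the lower bound for all $p\in[0,1]$.
\end{theorem}

Theorem \ref{Th:Main} follows from a more precise statement. We write $\Mat_k$ for the algebra of $k\times k$ complex matrices and $\tau$ for a maximally mixed state. Bell states are recalled in Section \ref{Sec:Pauli}.

\begin{theorem}\label{Th:Channels}
Let $n\ge1$ and $0\le s\le n$ be integers, and let $q\ge2n$ be a power of $2$. Put
$$L=2nq^2\qquad\text{and}\qquad M=(4^n-1)^{q^2}\,2^L\le 2^{2L}.$$
There are explicit channels $\Psi:\Mat_{2^L}\to\Mat_{2^n}$ and $\Phi:\Mat_{2^L}\to\Mat_M$, both mapping $\tau$ to $\tau$, with the following properties.
\begin{enumerate}[\rm(i)]
\item For every $r\ge1$, $\;H_1(\Psi^{\otimes r})\ge r\,\big(n-3n/\sqrt q\big)$.
\item For every $r\ge1$, $\;H_1(\Phi^{\otimes r})\ge r\,\big(\log M-3q^22^{-s}\big)$.
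\item For every Bell state $\beta$ on $\C^{2^L}\otimes\C^{2^L}$,
$$\rank\,(\Phi\otimes\Psi)(\beta)\le q^22^sM.$$
\end{enumerate}
Consequently, for every $p\in[0,1]$ and $r\ge1$,
\begin{align}\label{Eq:Gap}
\gap_p(\Phi^{\otimes r},\Psi^{\otimes r})\ge r\Big(n-\frac{3n}{\sqrt q}-\frac{3q^2}{2^s}-s-2\log q\Big).
\end{align}
\end{theorem}

\begin{example}
For $n=1024$, $q=2^{16}$ and $s=32$, the channel $\Psi$ has $1024$ output qubits and the gap is at least $945$ bits.
\end{example}

Our first corollary concerns classical communication. It shows that an almost useless channel becomes almost perfect in the presence of another almost useless channel.

\begin{corollary}\label{Cor:Holevo}
For every $n\ge256$, there are channels $\Phi$ and $\Psi$ on polynomially many qubits such that $\Psi$ has $n$ output qubits and
$$\chi(\Phi)\le\frac3n,\qquad\chi(\Psi)\le\frac3n,\qquad\chi(\Phi\otimes\Psi)\ge n-20\log n-5.$$
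Conversely, $\chi(\Phi\otimes\Psi)\le\chi(\Phi)+n$ whenever $\Psi$ has $n$ output qubits.
\end{corollary}

Next, we obtain extensive violations.

\begin{corollary}\label{Cor:Extensive}
For every $\eps\in(0,1)$, there are a number $K=O(\eps^{-4})$ and an integer $n$ such that the following hold for every positive multiple $N$ of $n$. All channels below have at most $KN$ input qubits and at most $KN$ output qubits.
\begin{enumerate}[\rm(a)]
\item There are two channels, one of which has $N$ output qubits, whose gap is at least $(1-\eps)N$ for every $p\in[0,1]$.
\item There is a channel $\Lambda$ with $\chi(\Lambda)\le\eps N$ and $\chi(\Lambda\otimes\Lambda)\ge(1-\eps)N$.
\end{enumerate}
\end{corollary}

Lastly, recall that the {\it entanglement of formation} $E_F$ of a bipartite state is the smallest average entanglement entropy among its decompositions into pure states.

\begin{corollary}\label{Cor:EoF}
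For every $n\ge256$, there are bipartite states $\rho$ and $\sigma$ such that one of the two systems of $\rho$ consists of $n$ qubits and
$$E_F(\rho)\ge n-\frac3n,\qquad E_F(\sigma\otimes\rho)\le E_F(\sigma)+20\log n+6.$$
\end{corollary}

\begin{remark}
In Proposition \ref{Prop:HW} the two channels have the same output dimension. Our absorbing channel $\Phi$ has a larger output than $\Psi$, and we do not determine the best constant when the two output dimensions are required to be equal. See Section \ref{Sec:Equal}.
\end{remark}

\subsection{Organization of Paper}

Section \ref{Sec:Background} collects the facts on entropy and on Pauli operators that we need. In Section \ref{Sec:Channels} we construct the two channels and study their joint output on a Bell state. Section \ref{Sec:Proof} bounds their individual output entropies, which completes the proof of Theorem \ref{Th:Channels}. Theorem \ref{Th:Main} and the corollaries are deduced in Section \ref{Sec:Applications}, and Section \ref{Sec:Discussion} discusses the scope of the construction.

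\section{Background in Quantum Information}\label{Sec:Background}

We use the following standard facts, for which we refer to \cite{Watrous}: the Stinespring dilation, the concavity and strong subadditivity of $S$, and the nonnegativity and monotonicity under channels of the relative entropy $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$ of two states. We also use that $S_p$ is nonincreasing in $p$, and is concave for $p\in[0,1]$. Conditional entropy is denoted by $S(A|B)=S(AB)-S(B)$, and $[k]=\{1,\ldots,k\}$.

\subsection{The General Upper Bound}\label{Sec:Upper}

The next lemma is well known (compare \cite{WY}). We include its proof for completeness.

\begin{lemma}\label{Lem:Upper}
Let $p\in[0,1]$, and let $\Psi$ have output dimension $d$. For every channel $\Phi$,
$$H_p(\Phi\otimes\Psi)\ge H_p(\Phi)\qquad\text{and}\qquad\chi(\Phi\otimes\Psi)\le\chi(\Phi)+\log d.$$
\end{lemma}

\begin{proof}
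We claim that for every joint input $\rho$ there is an ensemble $(\lambda_k,\rho_k)$, whose average is the first marginal of $\rho$, such that
\begin{align}\label{Eq:Ensemble}
S_p\big((\Phi\otimes\Psi)(\rho)\big)\ge\sum_k\lambda_kS_p\big(\Phi(\rho_k)\big).
\end{align}
By concavity we may assume that $\rho$ is pure. Stinespring isometries of $\Phi$ and $\Psi$ turn it into a pure state on $B_1E_1B_2E_2$, where $B_1,B_2$ are the outputs and $E_1,E_2$ the environments.

Measure $E_2$ in an orthonormal basis. By concavity, the average entropy of $B_1B_2$ does not increase. Each conditional state is pure on $B_1E_1B_2$, so this entropy equals that of $E_1$. Now measure $B_2$ in an orthonormal basis. The average entropy of $E_1$ does not increase, and it now equals that of $B_1$. Both measurements commute with the isometry of $\Phi$, so the conditional states of $B_1$ are the outputs of an ensemble as in \eqref{Eq:Ensemble}.

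The first assertion follows at once. For the second, apply \eqref{Eq:Ensemble} with $p=1$ to each signal state, and bound the entropy of the average output by $S(B_1B_2)\le S(B_1)+\log d$.
\end{proof}

\subsection{Predicting a Bit}

We will need the following standard comparison between conditional entropy and guessing bias.

\begin{lemma}\label{Lem:Bit}
Let $\proj0\otimes\eta_0+\proj1\otimes\eta_1$ be a state of a classical bit $a$ and a quantum system $B$, and let $b=\|\eta_0-\eta_1\|_1$. Then
$$1-S(a|B)\le\log(1+b)\le\tfrac32\,b.$$
\end{lemma}

\begin{proof}
Let $\zeta=\frac12(\eta_0+\eta_1+|\eta_0-\eta_1|)$ and $\eta=\eta_0+\eta_1$. Then $\eta_0,\eta_1\le\zeta$ and $\Tr\zeta=(1+b)/2$. Operator monotonicity of the logarithm gives $\Tr\eta_a\log\eta_a\le\Tr\eta_a\log\zeta$ for $a=0,1$. Hence
$$-S(a|B)\le\Tr\eta(\log\zeta-\log\eta)=\log\Tr\zeta-D\big(\eta\,\|\,\zeta/\Tr\zeta\big)\le\log\frac{1+b}2.$$
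The last inequality of the lemma holds because $1/\ln2<3/2$.
\end{proof}

\subsection{Pauli Operators and Bell States}\label{Sec:Pauli}

A {\it Pauli operator} on $k$ qubits is a tensor product of $k$ matrices chosen among the identity and the three Pauli matrices $X,Y,Z$. These $4^k$ self-adjoint unitaries are orthogonal for the trace inner product. Any two of them commute or anticommute, and their product is a scalar multiple of a third. Averaging $U\rho U$ over all Pauli operators $U$ gives $\tau$, for every state $\rho$.

On $k$ qubits there are $2k$ pairwise anticommuting Pauli operators, namely
\begin{align}\label{Eq:JW}
Z_1\cdots Z_{j-1}X_j\quad\text{and}\quad Z_1\cdots Z_{j-1}Y_j,\qquad j\in[k],
\end{align}
where a subscript indicates the qubit acted upon.

A {\it Bell state} on $\C^{2^k}\otimes\C^{2^k}$ is the pure state given by a vector
$$2^{-k/2}\sum_{j}U|j\rangle\otimes|j\rangle,$$
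with $U$ a Pauli operator. The average of the $4^k$ Bell states is $\tau$. Since every Pauli operator $W$ satisfies $W^t=\pm W$, the expectation of $W\otimes W$ in any Bell state is $1$ or $-1$.

\subsection{Absorption by Anticommuting Unitaries}

The sum of $q$ anticommuting self-adjoint unitaries has norm $\sqrt q$. This bound survives multiplication by commuting contractions, and so it holds in every state, however entangled.

\begin{lemma}[Absorption]\label{Lem:Absorption}
Let $\gamma_1,\ldots,\gamma_q$ be pairwise anticommuting self-adjoint unitaries. Let $R_1,\ldots,R_q$ be self-adjoint contractions that commute with each other and with all the $\gamma_t$. Then, for every state $\rho$,
$$\sum_{t=1}^q\Tr(\rho\,\gamma_tR_t)\le\sqrt q.$$
\end{lemma}

\begin{proof}
The operators $\gamma_tR_t$ are self-adjoint and pairwise anticommute. Therefore $\big(\sum_t\gamma_tR_t\big)^2=\sum_tR_t^2\le q$.
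\end{proof}

\section{The two channels}\label{Sec:Channels}

In this section and the next, $n,s,q,L,M$ are as in Theorem \ref{Th:Channels}.

\subsection{Proof Overview Part 1}

Both channels read the same array of Pauli operators $w_{y,i}$. The array has $q^2$ rows, indexed by the points $y$ of an affine plane, and $2n$ columns. Each row generates the algebra of $n$ qubits, but different rows do not commute in general.

The channel $\Psi$ transmits one entire row, chosen at random. The channel $\Phi$ transmits slightly less than half of every row: viewing the products of a row as a vector space of dimension $2n$ over $\F_2$, it keeps a random subspace of dimension $n-s$. Whatever their random choices, the two channels thus transmit $n-s$ independent observables in common. On a Bell state, this lowers the joint output entropy by $n-s$ bits. The choice of the row costs only $2\log q$ bits, and this gives item (iii).

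The lower bounds (i) and (ii) are treated in Section \ref{Sec:Proof}.

\subsection{The Array of Observables}

Let $\Y=\F_q^2$. Since $q\ge2n$, we may fix distinct elements $\alpha_1,\ldots,\alpha_{2n}$ of $\F_q$. The vectors
$$e_0=(0,1)\qquad\text{and}\qquad e_i=(1,\alpha_i),\quad i\in[2n],$$
point in $2n+1$ different directions. For $y,y'\in\Y$ and $i\in[2n]$, we write $y\sim_iy'$ if $y-y'$ is a nonzero multiple of $e_i$. The input system is made of two kinds of registers.

\begin{definition}[Key Registers]\label{Def:Key}
For each $i\in[2n]$ and each of the $q$ lines $\ell\subset\Y$ of direction $e_i$, we take a register of $q/2$ qubits. We label the $q$ anticommuting operators \eqref{Eq:JW} on this register as $\gamma_{y,i}$, $y\in\ell$.
\end{definition}

This defines $\gamma_{y,i}$ for all $y\in\Y$ and $i\in[2n]$, and
\begin{align}\label{Eq:KeyRelations}
\gamma_{y,i}\text{ and }\gamma_{y',i'}\text{ anticommute}\iff i=i'\text{ and }y\sim_iy'.
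\end{align}

On $n$ qubits, consider the Pauli operators $P_1,\ldots,P_{2n}$ given, in this order, by
$$Z_1,\ X_1,\ Z_1Z_2,\ X_2,\ Z_2Z_3,\ X_3,\ \ldots,\ Z_{n-1}Z_n,\ X_n.$$
They satisfy
\begin{align}\label{Eq:DataRelations}
P_i\text{ and }P_{i'}\text{ anticommute}\iff|i-i'|=1.
\end{align}
For $u\in\F_2^{2n}$, let $P(u)$ be the Pauli operator proportional to $\prod_iP_i^{u_i}$. All the $X_j$ and $Z_j$ are products of the $P_i$, so $u\mapsto P(u)$ enumerates the $4^n$ Pauli operators.

\begin{definition}[Data Registers]
For each $y\in\Y$, we take a register $Q_y$ of $n$ qubits, and we denote by $P_{y,i}$ the operator $P_i$ acting on $Q_y$.
\end{definition}

There are $nq^2$ key qubits and $nq^2$ data qubits, hence $L$ qubits in total. The array is
\begin{align}\label{Eq:Array}
w_{y,i}=\gamma_{y,i}\otimes P_{y,i},\qquad y\in\Y,\ i\in[2n].
\end{align}
Let $V=(\F_2^{2n})^{\Y}$. An element $v\in V$ has {\it rows} $v_y\in\F_2^{2n}$ and entries $v_{y,i}\in\F_2$. We let $W_v$ be the Pauli operator proportional to $\prod_{y,i}w_{y,i}^{v_{y,i}}$. Looking at the data registers, one sees that the operators $W_v$, $v\in V$, are pairwise distinct. For $u\in\F_2^{2n}$, we denote by $u[y]\in V$ the element whose row $y$ is $u$ and whose other rows vanish.

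\subsection{Definition of the Channels}

For $a\in\F_2^{2n}$, let $U_a$ be the Pauli operator on $n$ qubits such that $U_aP_iU_a=(-1)^{a_i}P_i$ for all $i$. Since the $P_i$ generate $\Mat_{2^n}$, a Pauli operator is determined by these signs. Thus $U_a$ is well defined, and $a\mapsto U_a$ enumerates the Pauli operators.

\begin{definition}[The Absorbed Channel]
For $y\in\Y$, let $\Psi_y$ be the following channel. It measures the commuting observables $\gamma_{y,1},\ldots,\gamma_{y,2n}$, with outcomes $(-1)^{a_1},\ldots,(-1)^{a_{2n}}$. It then applies $U_a$ to $Q_y$, outputs $Q_y$, and discards everything else. We define
$$\Psi=\frac1{q^2}\sum_{y\in\Y}\Psi_y.$$
\end{definition}

Let $\Pi_{y,a}$ be the projections of this measurement. The adjoint of $\Psi_y$ satisfies
\begin{align}\label{Eq:PsiAdjoint}
\Psi_y^*\big(P(u)\big)=\sum_a(-1)^{a\cdot u}\,\Pi_{y,a}\otimes P(u)=\Big(\prod_i\gamma_{y,i}^{u_i}\Big)\otimes P(u)=\pm W_{u[y]},
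\end{align}
where $P(u)$ acts on $Q_y$ in the two middle expressions. This operator is traceless for $u\ne0$, so $\Psi(\tau)=\tau$.

To define $\Phi$, we fix an $\F_2$-linear identification of $\F_2^{2n}$ with the field $\F_{4^n}$, and an $\F_2$-subspace $C$ of dimension $n-s$. The group $G=(\F_{4^n}^\times)^\Y$ acts on $V$ by multiplying each row by a scalar.

\begin{definition}[The Absorbing Channel]
For $g\in G$, let
$$A_g=\{v\in V:\ v_y\in g_yC\text{ for every }y\in\Y\}$$
and
\begin{align}\label{Eq:Phig}
\Phi_g(\rho)=2^{-L}\sum_{v\in A_g}\Tr(\rho W_v)\,W_v.
\end{align}
We define
$$\Phi(\rho)=\frac1{|G|}\sum_{g\in G}\proj g\otimes\Phi_g(\rho).$$
\end{definition}

Since $A_g$ is a subspace of $V$, the operators $W_v$, $v\in A_g$, span a unital $^*$-subalgebra of $\Mat_{2^L}$. The map $\Phi_g$ is the trace-preserving conditional expectation onto this subalgebra, so it is a unital channel with $\Phi_g^*=\Phi_g$. Concretely, it applies a uniformly random Pauli operator among those that commute with all the $W_v$, $v\in A_g$. The channel $\Phi$ has output dimension $|G|\,2^L=M$, and $\Phi(\tau)=\tau$.

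\subsection{The Output of a Bell State}

\begin{proof}[Proof of Theorem \ref{Th:Channels} {\rm(iii)}]
Fix $g\in G$ and $y\in\Y$, and let $\eta=(\Phi_g\otimes\Psi_y)(\beta)$. If $u\in g_yC$, then $u[y]\in A_g$, so $\Phi_g^*$ fixes $W_{u[y]}$. By \eqref{Eq:PsiAdjoint},
$$\epsilon_u:=\Tr\big[\eta\,\big(W_{u[y]}\otimes P(u)\big)\big]=\pm\Tr\big[\beta\,\big(W_{u[y]}\otimes W_{u[y]}\big)\big]\in\{1,-1\}.$$
Thus the self-adjoint contraction
$$J=\frac1{2^{n-s}}\sum_{u\in g_yC}\epsilon_u\,W_{u[y]}\otimes P(u)$$
satisfies $\Tr(\eta J)=1$. It follows that the support of $\eta$ lies in the eigenspace of $J$ for the eigenvalue $1$. The sum defining $J$ involves $2^{n-s}$ distinct Pauli operators on $L+n$ qubits, whence
$$\rank\eta\le\Tr J^2=\frac{2^{L+n}}{2^{n-s}}=2^{L+s}.$$
Finally, $(\Phi\otimes\Psi)(\beta)$ is a mixture of $|G|\,q^2$ states of the form $\proj g\otimes\eta$. Its rank is therefore at most $|G|\,q^22^{L+s}=q^22^sM$.
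\end{proof}

\section{Proof of Theorem \ref{Th:Channels}}\label{Sec:Proof}

\subsection{Proof Overview Part 2}

It remains to prove that each channel, used by itself, has nearly maximal output entropy on every input.

For $\Psi$, it is enough to show that the key $a$ is almost uniform given the data register that it encrypts. We treat the bits of the key one at a time. When $y$ moves along a line of direction $e_i$, the observables that produce the $i$-th bit anticommute, while the observables available for predicting that bit commute. Lemma \ref{Lem:Absorption} then bounds the average bias by $1/\sqrt q$. This is done in Section \ref{Sec:Psi}.

For $\Phi$, we compute the purity of the output. After averaging over $G$, it depends on the input only through one coefficient for each orbit of $G$ on $V$. The orbits are indexed by sets of rows. We bound the coefficients in Lemmas \ref{Lem:Positivity} and \ref{Lem:Radical}, and we sum the expansion in Section \ref{Sec:Sum}.

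\subsection{The Absorbed Channel}\label{Sec:Psi}

Fix $r\ge1$ and an input state $\rho$ of $\Psi^{\otimes r}$. A superscript $(j)$ refers to the $j$-th copy of the input system. For $\by=(y_1,\ldots,y_r)\in\Y^r$, let
$$\Psi_\by=\Psi_{y_1}\otimes\cdots\otimes\Psi_{y_r}.$$
Then $\Psi^{\otimes r}=\E_\by\Psi_\by$, where $\by$ is uniformly distributed. The channel $\Psi_\by$ measures the observables $\gamma^{(j)}_{y_j,i}$, which yields a key $\ba=(a_{j,i})$ of $2nr$ bits. It uses this key to encrypt the register $Q_\by=Q^{(1)}_{y_1}\cdots Q^{(r)}_{y_r}$.

\begin{definition}
For $j\in[r]$ and $i\in[2n]$, let $\mathcal R_{j,i}(\by)$ be the $^*$-algebra generated by all operators on $Q_\by$ and by the $\gamma^{(k)}_{y_k,l}$ with $(k,l)\ne(j,i)$. The {\it bias} of the bit $a_{j,i}$ is
$$b_{j,i}(\by)=\max\Big\{\Tr\big(\rho\,\gamma^{(j)}_{y_j,i}R\big):\ R\in\mathcal R_{j,i}(\by),\ R=R^*,\ \|R\|\le1\Big\}.$$
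\end{definition}

\subsubsection{Reduction to Single Bits}

\begin{lemma}\label{Lem:Reduction}
For every $\by\in\Y^r$,
$$nr-S\big(\Psi_\by(\rho)\big)\le\frac32\sum_{j=1}^r\sum_{i=1}^{2n}b_{j,i}(\by).$$
\end{lemma}

\begin{proof}
Let $\eta$ be the joint state of the classical key $\ba$ and the register $Q_\by$ before encryption, and let $\eta_Q$ be its marginal on $Q_\by$. Consider the channel that reads the key, applies the corresponding Pauli operator to $Q_\by$, and discards the key. It maps $\eta$ to $\Psi_\by(\rho)$. It maps $\tau\otimes\eta_Q$ to $\tau$, because a uniform key selects a uniform Pauli operator. By monotonicity of the relative entropy,
$$nr-S\big(\Psi_\by(\rho)\big)=D\big(\Psi_\by(\rho)\,\|\,\tau\big)\le D(\eta\,\|\,\tau\otimes\eta_Q)=2nr-S(\ba|Q_\by).$$
Let $B_{j,i}$ be the system formed by $Q_\by$ and all the key bits other than $a_{j,i}$. The chain rule and strong subadditivity give
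$$2nr-S(\ba|Q_\by)\le\sum_{j,i}\big(1-S(a_{j,i}|B_{j,i})\big).$$

We apply Lemma \ref{Lem:Bit} to each term. Fix $(j,i)$, and let $\Pi_{\ba'}$ be the projections that describe the measurement of the other bits $\ba'$. In the notation of that lemma,
$$\eta_0-\eta_1=\sum_{\ba'}\proj{\ba'}\otimes\Tr'\big(\gamma^{(j)}_{y_j,i}\,\Pi_{\ba'}\,\rho\big),$$
where $\Tr'$ is the partial trace over all registers except $Q_\by$. By duality of the trace norm, there are self-adjoint contractions $R_{\ba'}$ on $Q_\by$ such that
$$\|\eta_0-\eta_1\|_1=\Tr\big(\rho\,\gamma^{(j)}_{y_j,i}R\big),\qquad\text{where}\quad R=\sum_{\ba'}\Pi_{\ba'}\otimes R_{\ba'}.$$
This $R$ is a self-adjoint contraction in $\mathcal R_{j,i}(\by)$, so $\|\eta_0-\eta_1\|_1\le b_{j,i}(\by)$.
\end{proof}

\subsubsection{Absorption Along Lines}

\begin{lemma}\label{Lem:Bias}
For all $j\in[r]$ and $i\in[2n]$, one has $\E_\by\,b_{j,i}(\by)\le1/\sqrt q$.
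\end{lemma}

\begin{proof}
Given $\by\in\Y^r$ and $t\in\F_q$, define $\by(t)\in\Y^r$ by
$$y_j(t)=y_j+te_i\qquad\text{and}\qquad y_k(t)=y_k+te_0\quad\text{for }k\ne j.$$
Put $\gamma_t=\gamma^{(j)}_{y_j(t),i}$, and choose $R_t\in\mathcal R_{j,i}(\by(t))$ attaining $b_{j,i}(\by(t))$. We verify the hypotheses of Lemma \ref{Lem:Absorption} by means of \eqref{Eq:KeyRelations}.
\begin{itemize}
\item If $t\ne t'$, then $y_j(t)\sim_iy_j(t')$, so $\gamma_t$ and $\gamma_{t'}$ anticommute.
\item Every $\gamma_t$ commutes with every $R_{t'}$. Indeed, no generator of $\mathcal R_{j,i}(\by(t'))$ acts on a key register of direction $e_i$ in the $j$-th copy.
\item If $t\ne t'$, then the algebras $\mathcal R_{j,i}(\by(t))$ and $\mathcal R_{j,i}(\by(t'))$ commute. Their data registers are disjoint, since $y_k(t)\ne y_k(t')$ for all $k$. Two of their key observables could only anticommute if $y_k(t)\sim_ly_k(t')$ for some $(k,l)\ne(j,i)$. For $k=j$, the difference of these points has direction $e_i$, whereas $l\ne i$. For $k\ne j$, it has direction $e_0$, which is none of the directions $e_1,\ldots,e_{2n}$.
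\end{itemize}
We conclude that $\sum_{t\in\F_q}b_{j,i}(\by(t))\le\sqrt q$ for every $\by$. If $\by$ is uniform on $\Y^r$, then so is each $\by(t)$. Taking expectations gives $q\,\E_\by b_{j,i}(\by)\le\sqrt q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Channels} {\rm(i)}]
By concavity of the entropy and Lemmas \ref{Lem:Reduction} and \ref{Lem:Bias},
\[S\big(\Psi^{\otimes r}(\rho)\big)\ge\E_\by\,S\big(\Psi_\by(\rho)\big)\ge nr-\frac32\cdot\frac{2nr}{\sqrt q}.\qedhere\]
\end{proof}

\subsection{The Absorbing Channel}\label{Sec:Phi}

Fix $r\ge1$ and an input state $\rho$ of $\Phi^{\otimes r}$. The $r$ copies of the array \eqref{Eq:Array} form a single array, whose rows are indexed by the disjoint union $\Y_r$ of $r$ copies of $\Y$. We extend the relation $\sim_i$ to $\Y_r$ by declaring that rows in different copies are unrelated, so that \eqref{Eq:KeyRelations} remains valid. Put
$$V_r=(\F_2^{2n})^{\Y_r}\qquad\text{and}\qquad G_r=(\F_{4^n}^\times)^{\Y_r},$$
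and define $W_v$ and $A_g$ as before for $v\in V_r$ and $g\in G_r$. Then $\Phi^{\otimes r}$ is given by the same formulas as $\Phi$, with $V_r,G_r,rL$ in place of $V,G,L$.

\subsubsection{Expansion over Orbits}

For $v\in V_r$, let $\supp v=\{y\in\Y_r:v_y\ne0\}$. Two elements of $V_r$ lie in the same orbit of $G_r$ exactly when they have the same support. To each $T\subset\Y_r$ we attach the coefficient
$$c_T(\rho)=\sum_{v:\ \supp v=T}\big(\Tr\rho W_v\big)^2.$$

\begin{lemma}\label{Lem:Expansion}
With $\kappa=(2^{n-s}-1)/(4^n-1)\le2^{-n-s}$, one has
$$\Tr\big[\Phi^{\otimes r}(\rho)^2\big]=M^{-r}\sum_{T\subset\Y_r}\kappa^{|T|}\,c_T(\rho).$$
\end{lemma}

\begin{proof}
By \eqref{Eq:Phig} and the orthogonality of distinct Pauli operators,
\begin{align*}
\Tr\big[\Phi^{\otimes r}(\rho)^2\big]&=\frac1{|G_r|^2}\sum_{g\in G_r}2^{-rL}\sum_{v\in A_g}\big(\Tr\rho W_v\big)^2\\
&=M^{-r}\sum_{v\in V_r}\mathbb P(v\in A_g)\,\big(\Tr\rho W_v\big)^2,
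\end{align*}
where $g$ is uniform on $G_r$. The elements $g_y^{-1}v_y$, $y\in\supp v$, are independent and uniform on $\F_{4^n}^\times$. Each of them belongs to $C$ with probability $\kappa$, so $\mathbb P(v\in A_g)=\kappa^{|\supp v|}$.
\end{proof}

\subsubsection{Bounds on the Coefficients}

Define $\omega(u,v)\in\F_2$ by $W_uW_v=(-1)^{\omega(u,v)}W_vW_u$. This is an alternating bilinear form on $V_r$. Its matrix is the adjacency matrix of the graph in which two entries of the array are joined when they anticommute. The {\it radical} of a subspace $F\subset V_r$ is
$$\rad F=\{v\in F:\ \omega(u,v)=0\text{ for all }u\in F\}.$$

\begin{lemma}\label{Lem:Positivity}
For every subspace $F\subset V_r$ and every state $\rho$,
$$\sum_{v\in F}\big(\Tr\rho W_v\big)^2\le\sqrt{|F|\,|\rad F|}.$$
\end{lemma}

\begin{proof}
Write $W_uW_v=\zeta\,W_{u+v}$. This product is self-adjoint if $\omega(u,v)=0$ and skew-adjoint otherwise, so $\zeta^2=(-1)^{\omega(u,v)}$. Consequently, the self-adjoint operator $\Theta=\sum_{v\in F}W_v\otimes W_v$ satisfies
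$$\Theta^2=\sum_{v\in F}\Big(\sum_{u\in F}(-1)^{\omega(u,u+v)}\Big)W_v\otimes W_v=|F|\sum_{v\in\rad F}W_v\otimes W_v,$$
where we used that $\omega(u,u+v)=\omega(u,v)$. Thus $\|\Theta\|^2\le|F|\,|\rad F|$. The sum to be bounded equals $\Tr[(\rho\otimes\rho)\Theta]$, which is at most $\|\Theta\|$ because $\rho\otimes\rho$ is a state.
\end{proof}

The next lemma is the reason for arranging the $P_i$ along a path in \eqref{Eq:DataRelations}.

\begin{lemma}\label{Lem:Radical}
For $T\subset\Y_r$, let $F_T=\{v\in V_r:\supp v\subset T\}$. Then $\dim\rad F_T\le|T|$.
\end{lemma}

\begin{proof}
Let $v\in\rad F_T$. For all $y\in T$ and $i\in[2n]$, the operator $W_v$ commutes with $w_{y,i}$. By \eqref{Eq:KeyRelations} and \eqref{Eq:DataRelations}, this reads
$$v_{y,i+1}=v_{y,i-1}+\sum_{y'\in T:\ y'\sim_iy}v_{y',i}$$
in $\F_2$, with the convention $v_{y,0}=v_{y,2n+1}=0$. By induction on $i$, the vector $v$ is determined by its first column $(v_{y,1})_{y\in T}$.
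\end{proof}

\subsubsection{Summing the Expansion}\label{Sec:Sum}

\begin{proof}[Proof of Theorem \ref{Th:Channels} {\rm(ii)}]
Since $\dim F_T=2n|T|$, Lemmas \ref{Lem:Positivity} and \ref{Lem:Radical} give
$$c_T(\rho)\le\sum_{v\in F_T}\big(\Tr\rho W_v\big)^2\le2^{(n+1/2)|T|}.$$
Inserting this in Lemma \ref{Lem:Expansion}, we obtain
$$\Tr\big[\Phi^{\otimes r}(\rho)^2\big]\le M^{-r}\sum_{T\subset\Y_r}2^{(1/2-s)|T|}=M^{-r}\big(1+2^{1/2-s}\big)^{rq^2}.$$
As $S\ge S_2$ and $\sqrt2/\ln2<3$, it follows that
\[S\big(\Phi^{\otimes r}(\rho)\big)\ge r\log M-rq^2\log\big(1+2^{1/2-s}\big)\ge r\big(\log M-3q^22^{-s}\big).\qedhere\]
\end{proof}

\begin{proof}[Proof of \eqref{Eq:Gap}]
For $p\in[0,1]$ we have $S_1\le S_p\le S_0$. Hence the lower bounds (i) and (ii) also hold for $H_p$. Using a product of $r$ Bell states as input, (iii) gives
$$H_p(\Phi^{\otimes r}\otimes\Psi^{\otimes r})\le r\,(\log M+s+2\log q).$$
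Subtracting, we obtain \eqref{Eq:Gap}. This completes the proof of Theorem \ref{Th:Channels}.
\end{proof}

\section{Proof of Theorem \ref{Th:Main} and of the corollaries}\label{Sec:Applications}

\subsection{The Maximal Violation}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
The upper bound follows from Lemma \ref{Lem:Upper}. For the lower bound, let $n=\lfloor\log d\rfloor\ge2$. Let $q$ be the power of $2$ with $n^2\le q<2n^2$, so that $q\ge2n$, and let $s=2\log q<4\log n+2$.

If $s\le n$, then \eqref{Eq:Gap} with $r=1$ gives
$$\gap_p(\Phi,\Psi)\ge n-6-4\log q\ge n-8\log n-10.$$
If $s>n$, then $n-8\log n-10$ is negative, and any pair of channels satisfies the same bound. In both cases, we conclude by noting that $\log d-1<n\le\log d$.
\end{proof}

\subsection{Classical Communication}

The Holevo information of a channel is at most the logarithm of its output dimension minus its minimum output entropy. Thus the channels of Theorem \ref{Th:Channels} satisfy
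\begin{align}\label{Eq:ChiUpper}
\chi(\Psi^{\otimes r})\le\frac{3nr}{\sqrt q}\qquad\text{and}\qquad\chi(\Phi^{\otimes r})\le\frac{3rq^2}{2^s}.
\end{align}
Now use the uniform ensemble of Bell states as input for $\Phi\otimes\Psi$. The average output is $\tau$, whose entropy is $\log M+n$. By (iii), each output has entropy at most $\log M+s+2\log q$. Therefore
\begin{align}\label{Eq:ChiLower}
\chi(\Phi\otimes\Psi)\ge n-s-2\log q.
\end{align}

\begin{proof}[Proof of Corollary \ref{Cor:Holevo}]
Let $q$ be the power of $2$ with $n^4\le q<2n^4$, and let $s=3\log q$. Then $s<12\log n+3\le n$ for $n\ge256$, and $L<8n^9$. Moreover,
\begin{align}\label{Eq:Parameters}
\frac{3n}{\sqrt q}\le\frac3n,\qquad\frac{3q^2}{2^s}=\frac3q\le\frac3n,\qquad s+2\log q\le20\log n+5.
\end{align}
The three bounds now follow from \eqref{Eq:ChiUpper} and \eqref{Eq:ChiLower}. The converse statement is part of Lemma \ref{Lem:Upper}.
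\end{proof}

\subsection{Extensive Violations}

\begin{proof}[Proof of Corollary \ref{Cor:Extensive}]
Let $q$ be the smallest power of $2$ with $q\ge1024\,\eps^{-2}$. Put $n=q/2$, $s=2\log q$ and $K=5q^2$. Since $q\ge1024$, we have $s\le n$ and $3+4\log q\le\frac32\sqrt q$. Hence
\begin{align}\label{Eq:Loss}
\frac{3n}{\sqrt q}+\frac{3q^2}{2^s}+s+2\log q\le3\sqrt q=\frac{6n}{\sqrt q}\le\eps n.
\end{align}
Write $N=rn$. The channels $\Phi^{\otimes r}$ and $\Psi^{\otimes r}$ have $rL=2q^2N$ input qubits. Their outputs fit in $4q^2N$ and $N$ qubits, respectively. Part (a) follows from \eqref{Eq:Gap} and \eqref{Eq:Loss}.

For (b), we combine the two channels by the usual switch construction \cite{FW,Wang}. The channel $\Lambda$ has $rL+1$ input qubits. It measures the first one and discards the result. Depending on that result, it maps the state $\rho$ of the remaining qubits to
$$\Phi^{\otimes r}(\rho)\otimes\tau\qquad\text{or}\qquad\tau\otimes\Psi^{\otimes r}(\rho),$$
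both viewed as states on $\C^{M^r}\otimes\C^{2^N}$. Its input and its output each fit in $KN$ qubits.

By (i), (ii), \eqref{Eq:Loss} and concavity, every output of $\Lambda$ has entropy within $\eps N$ of the maximum. Thus $\chi(\Lambda)\le\eps N$. If the switches of two copies of $\Lambda$ are set to opposite values, then $\Lambda\otimes\Lambda$ acts as $(\Phi\otimes\Psi)^{\otimes r}$, up to a fixed maximally mixed factor. By \eqref{Eq:ChiLower} and \eqref{Eq:Loss},
\[\chi(\Lambda\otimes\Lambda)\ge r\,\chi(\Phi\otimes\Psi)\ge(1-\eps)N.\qedhere\]
\end{proof}

\subsection{Entanglement of Formation}

We use the correspondence between channels and bipartite states of \cite{MSW}.

\begin{proof}[Proof of Corollary \ref{Cor:EoF}]
Take the parameters of the proof of Corollary \ref{Cor:Holevo}. Let $\rho$ and $\sigma$ be the images of $\tau$ under Stinespring isometries of $\Psi$ and $\Phi$, each split between output and environment. Every pure state in the support of $\rho$ has entanglement entropy at least $H_1(\Psi)$, and likewise for $\sigma$ and $\Phi$. By \eqref{Eq:Parameters},
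$$E_F(\rho)\ge n-\frac3n\qquad\text{and}\qquad E_F(\sigma)\ge\log M-\frac3n.$$
Since $\tau\otimes\tau$ is the average of the Bell states, $\sigma\otimes\rho$ is the average of their images under the two isometries. These images are pure. By (iii) and \eqref{Eq:Parameters}, each has entanglement entropy at most $\log M+20\log n+5$. This bounds $E_F(\sigma\otimes\rho)$ and proves the corollary.
\end{proof}

\section{Discussion}\label{Sec:Discussion}

\subsection{Equal Output Dimensions}\label{Sec:Equal}

The channel $\Phi$ must carry half of every row, because it does not know which row $\Psi$ will select. Corollary \ref{Cor:Extensive} keeps the resulting overhead bounded for fixed $\eps$, but the bound grows as $\eps\to0$. To balance the two outputs in this construction, $\Psi$ would have to transmit half of the rows at once. Lemma \ref{Lem:Bias} does not extend to that setting, as it needs many choices of the seed with disjoint data registers. We do not know whether $\gap_1=(1-o(1))\log d$ is possible when both channels have output dimension $d$. Nor do we know whether $\log d-\Delta_1(d)$ tends to infinity.

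\subsection{Other Orders and Regularization}

Our examples are specific to the range $p\le1$. For any fixed $y$, some input makes the output of $\Psi_y$ pure. The corresponding output of $\Psi$ has an eigenvalue at least $q^{-2}$, so $H_p(\Psi)\le\frac{2p}{p-1}\log q$ for $p>1$. Theorem \ref{Th:Main} and Proposition \ref{Prop:HW} are thus complementary. Together they show that $\Delta_p(d)=(1-o(1))\log d$ for every fixed $p\ge0$.

Finally, items (i) and (ii) of Theorem \ref{Th:Channels} hold for all tensor powers. The bounds of Theorem \ref{Th:Main} and Corollary \ref{Cor:Holevo} therefore remain valid if $H_p$ and $\chi$ are replaced by their regularizations. In particular, regularizing does not reduce the leading order of the largest violation.

\end{document}
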